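# Strict inequalities between the spectral exponents of Sturmian Hamiltonians at every coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cao and Yu proved that, for eventually periodic frequencies and coupling $\lambda\ge240$, four exponents of the Sturmian Hamiltonian are strictly ordered: the optimal Hölder exponent of the density of states, the dimension of the density of states, the dimension of the spectrum, and the transport exponent. We prove this for every $\lambda>0$ and every frequency of bounded type, and we show that transport is strictly sub-ballistic. For eventually periodic frequencies we also obtain their pressure formulas at every coupling.

## 1. Introduction

For $\lambda>0$, $\theta\in[0,1)$ and an irrational $\alpha=[a_1,a_2,\dots]$ with continued fraction denominators $q_n$, consider on $\ell^2(\mathbb Z)$
$$(Hg)(j)=g(j+1)+g(j-1)+\lambda\chi_{[1-\alpha,1)}(j\alpha+\theta \bmod 1)\,g(j).$$
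Let $\Sigma=\Sigma_\alpha$ be the spectrum and $\mathcal N$ the density of states measure. Write $\underline d(E)$ and $\overline d(E)$ for the lower and upper local dimensions of $\mathcal N$. The optimal Hölder exponent is $\gamma=\inf_\Sigma\underline d$. Put
$$\mathsf p(j,T)=\frac2T\int_0^\infty e^{-2t/T}|\langle e^{-itH}\delta_0,\delta_j\rangle|^2dt,\qquad 
\mathcal T^+=\lim_{k\to\infty}\limsup_{T\to\infty}\frac{\log\sum_j|j|^k\mathsf p(j,T)}{k\log T},$$
and define $\mathcal T^-$ with $\liminf$. The frequency has *bounded type* if $\sup a_n<\infty$.

### Known results

The chain
$$\gamma<\dim_H\mathcal N<\dim_H\Sigma<\mathcal T^\pm \tag{1.1}$$
was proved for the golden mean and all $\lambda>0$ by Damanik, Gorodetski and Yessen [DGY]. Cao and Yu [CY], extending Qu [Qu1], proved it for eventually periodic $\alpha$ and $\lambda\ge240$. For such $\alpha$ and $\lambda>20$ they also expressed the four exponents through a pressure function. These are the strongest results on (1.1) that I know.

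For eventually periodic $\alpha$, the trace map is hyperbolic at all couplings [Ca]. Consequences for dimensions, including the equality of the Hausdorff and box dimensions of $\Sigma$, and results at small coupling are in [Me, Gi].

For other frequencies, dimension formulas and transport bounds are known for $\lambda>20$ or $\lambda\ge24$ [LW, FLW, Qu2, DGLQ, CQ]. For bounded type, $\dim_H\Sigma\to1$ as $\lambda\to0$ [Lu], and [KL] reports work in progress on the corresponding non-stationary dynamics. The combinatorial hierarchy of the spectral bands is known at all couplings [BBL].

### New results

**Theorem A.** *Let $\lambda>0$ and let $\alpha$ have bounded type. There are constants $d^\pm$ such that $\underline d=d^-$ and $\overline d=d^+$ hold $\mathcal N$-almost everywhere. The exponents $\mathcal T^\pm$ do not depend on $\theta$, and $\mathcal T^+=\sup_\Sigma\overline d$. Moreover*
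$$0<\gamma<d^-<\dim_H\Sigma<\mathcal T^-,\qquad d^+<\dim_P\Sigma=\overline{\dim}_B\Sigma<\mathcal T^+<1 .$$

Since $d^-=\dim_H\mathcal N$, this contains (1.1). Two chains are needed because $d^-<d^+$ can occur [Qu2].

**Theorem B.** *Let $\lambda>0$ and $\mathbf a\in\mathbb N^k$. There is a strictly convex, decreasing $C^1$ function $P:\mathbb R\to\mathbb R$, depending only on $\lambda$ and $\mathbf a$, with the following property. For every $\alpha$ that is eventually periodic with period $\mathbf a$, the measure $\mathcal N$ is exact-dimensional and*
$$\gamma=-\frac{P(0)}{P'(-\infty)},\qquad \dim_H\mathcal N=-\frac{P(0)}{P'(0)},\qquad \mathcal T^\pm=\sup_\Sigma\overline d=-\frac{P(0)}{P'(+\infty)} .$$
*The number $D=\dim_H\Sigma=\dim_B\Sigma$ is the zero of $P$, and $D=-P(0)/P'(s)$ for some $s\in(0,D)$.*

Thus parts (i)–(v) and (vii) of [CY, Theorem 1.1] hold for all $\lambda>0$. The remaining part concerns the limit $\lambda\to\infty$.

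The range of couplings is optimal, since (1.1) fails at $\lambda=0$. Some condition on $\alpha$ is also necessary: at large coupling there are frequencies with $\dim_H\Sigma=1$ [LW], while always $\mathcal T^\pm\le1$.

### Method

Self-adjointness forces the rescaled trace polynomials to form a compact family of entire curves (§3). This gives hyperbolicity and transversality without any size condition on $\lambda$ (§4). Rotation numbers then give bounded covariation (§5). The main step is to show that the expansion rate cannot be uniform over the spectrum (§6). This yields strict convexity of the pressure (§7).

The escape region goes back to Sütő [Sü]. Green functions and normal families of entire curves are borrowed from Bedford–Smillie [BS] and Cantat [Ca]. The dichotomy in §6 is in the spirit of the template arguments of Tsujii–Zhang [TZ] and Leclerc [Le]. The transport argument follows [IRT, DT, DGY].

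### Quoted facts

Put
$$W_{-1}=\begin{pmatrix}1&-\lambda\\0&1\end{pmatrix},\quad W_0=\begin{pmatrix}E&-1\\1&0\end{pmatrix},\quad W_{n+1}=W_{n-1}W_n^{a_{n+1}}. \tag{1.2}$$

**(Q1)** [BIST, IRT] For $\theta=0$ and $n\ge1$, $W_n$ is the transfer matrix across the sites $1,\dots,q_n$. For $\ell<q_{n+1}$, the transfer matrix across $1,\dots,\ell$ is $W_0^{b_0}\cdots W_n^{b_n}$ with $0\le b_k\le a_{k+1}$. The set $\Sigma=\operatorname{supp}\mathcal N$ has Lebesgue measure zero.

**(Q2)** (Floquet theory.) For $n\ge0$, $\operatorname{tr}W_n$ is monic of degree $q_n$ and takes values in $[-2,2]$ only on $\mathbb R$. Its normalized zero counting measures converge to $\mathcal N$. The rotation number of $W_n(E)$ is monotone in $E$ and changes by $\pi$ between consecutive zeros of the trace.

**(Q3)** [MH] All phases give the same finite subwords of the potential. If all $a_n\le M$, each subword of length $\ell$ occurs in every window of length $C_M\ell$.

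**(Q4)** [DT, Theorem 7] For a bounded potential, let $\mathsf M(j,z)$ be the transfer matrix across $1,\dots,j$. There are $c,C>0$ such that, for $N,T\ge1$,
$$\sum_{j>N}\mathsf p(j,T)\le Ce^{-cN}+CT^3\int_{-C}^{C}\Big(\max_{1\le j\le N}\|\mathsf M(j,E+i/T)\|^2\Big)^{-1}dE .$$
The analogous bound holds on the left half-line.

**Conventions.** Fix $\lambda>0$ and $M$. Let $\mathbb A$ be the compact set of frequencies with all $a_n\le M$, and put $\alpha_n=[a_{n+1},a_{n+2},\dots]$. Constants, including those in $\lesssim$ and $\asymp$, are uniform in $\alpha\in\mathbb A$ and in the time indices. Note that $q_{n+1}\asymp q_n$ and $q_{n+2}\ge2q_n$. Entire maps carry the topology of locally uniform convergence. An entire map is called *real* if it is real on $\mathbb R$.

## 2. Trace maps and the Green function

For $A,B\in SL_2(\mathbb C)$ let $p(A,B)=(\operatorname{tr}A,\operatorname{tr}B,\operatorname{tr}AB)=(x,y,z)$. Fricke's identity says
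$$-\det(AB-BA)=x^2+y^2+z^2-xyz-4.$$
The surface
$$S=\{x^2+y^2+z^2-xyz=4+\lambda^2\}\subset\mathbb C^3$$
is smooth and carries the nowhere vanishing holomorphic form $\omega=dx\wedge dy/(2z-xy)$.

The trace map $f_a:p(A,B)\mapsto p(B,AB^a)$ consists of $a$ moves $(x,y,z)\mapsto(z,y,yz-x)$ followed by the exchange of $x$ and $y$. It preserves $S$ and sends $\omega$ to $-\omega$. We give $\omega$ the sign $(-1)^n$ at time $n$, so that it is invariant. The involution $\iota(x,y,z)=(y,x,xy-z)$ sends $p(A,B)$ to $p(B,A^{-1})$ and satisfies $f_a^{-1}=\iota f_a\iota$.

Given $\alpha$, write
$$f^n=f_{a_n}\circ\dots\circ f_{a_1},\qquad p_n=f^n(p)=(x_{n-1},x_n,z_n),$$
and $\varphi^n=f^n\circ\varphi$ for a curve $\varphi$. The line $\Gamma(E)=(2,E,E-\lambda)$ lies in $S$, and $\Gamma^n=p(W_{n-1},W_n)$. Define
$$U=\{p\in S:|x|>2,\ |y|>2,\ |z|>|xy|/2\},\qquad\Omega=S\setminus\iota U.$$
We say that $p$ *escapes* if some $p_n$ lies in $U$.

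**Lemma 2.1.**

(a) $f_aU\subset U$ and $f_a\Omega\subset\Omega$. If $p$ escapes, then $\liminf q_n^{-1}\log|x_n|>0$.

(b) If $p\in\Omega$, $n\ge2$ and $p_{n+2}\notin U$, then $\min(|x_{n-1}|,|x_n|)\le2$. The inequality is strict if $p$ is real.

(c) There is a compact set $X\subset S$ containing every $p\in\Omega$ with $p_6\notin U$.

*Proof.* On $V=\{|x|,|y|\ge2,\ |z|\ge|xy|/2\}$ we have $|z|\ge|x|$. Hence $|yz-x|\ge|yz|-|z|\ge|yz|/2$, strictly if $|y|>2$. So $V$ and $U$ are invariant, and any two trace maps send $V^*=V\cap\{|z|>2\}$ into $U$. Along an orbit in $U$, the positive numbers $\xi_n=\log|x_n/2|$ satisfy $\xi_{n+1}\ge a_{n+1}\xi_n+\xi_{n-1}$. This proves (a).

If $|x|,|y|>2$, then $p$ or $\iota p$ lies in $V^*$. The same holds for real $p$ with $|x|,|y|\ge2$, because then
$$(2z-xy)^2=4\lambda^2+(x^2-4)(y^2-4)>0.$$
So a failure of (b) would give $p_{n+2}\in U$ or $\iota p_{n-2}\in U$. Both are excluded.

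Suppose that $|x_{n-1}|,|x_{n+1}|\le2$, and let $a=a_{n+1}$. By Cayley–Hamilton, $B^a=s_aB-s_{a-1}I$, where $s_a$ is a polynomial of degree $a-1$ in $\operatorname{tr}B=x_n$. With $\tau=\operatorname{tr}B^a$, Fricke's identity for $(A,B^a)$ reads
$$x_{n-1}^2+x_{n+1}^2+\tau^2-x_{n-1}x_{n+1}\tau-4=\lambda^2s_a^2 .$$
Since $\tau$ has degree $a$ in $x_n$, this bounds $x_n$. In case (c), part (b) applies for $n=2,3,4$. So $x_2$ and $x_3$ are bounded, and therefore so are $p_3$ and $p$. ∎

Let $\beta_n=\alpha_0\cdots\alpha_{n-1}=(q_n+\alpha_nq_{n-1})^{-1}\asymp1/q_n$. For escaping $p$ define
$$G_\alpha(p)=\lim_n\beta_n\big(\log|x_n|+\alpha_n\log|x_{n-1}|\big).$$
For other $p$ put $G_\alpha(p)=0$.

**Lemma 2.2.** We have $G_\alpha=\beta_nG_{\alpha_n}\circ f^n$ and $G_\alpha(p)\le C\log(2+|p|)$. On the open set of escaping pairs $(\alpha,p)$, the function $G$ is continuous, positive and pluriharmonic in $p$, and $dG_\alpha\ne0$. It is also continuous on $\mathbb A\times\Omega$, where its sublevel sets are bounded.

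*Proof.* On $U$ the equation of $S$ gives $|z|\asymp|xy|$. Hence
$$\log|x_{n+1}|=a_{n+1}\log|x_n|+\log|x_{n-1}|+O(1).$$
Since $1/\alpha_n=a_{n+1}+\alpha_{n+1}$, the limit converges uniformly on $\mathbb A\times U$, and there
$$G_\alpha=\log|y|+\alpha\log|x|+O(1). \tag{2.1}$$
The functional equation is immediate, and positivity follows from Lemma 2.1(a).

Every $p$ equals $p(A,B)$ for $A=\left(\begin{smallmatrix}x&-1\\1&0\end{smallmatrix}\right)$ and $B=\left(\begin{smallmatrix}0&\xi\\-1/\xi&y\end{smallmatrix}\right)$, where $\xi+1/\xi=z$. As $x_n$ is the trace of a word of length at most $2q_n$, the upper bound follows.

If $p\in\Omega$ does not escape, then $p_n\in X$ for all $n$. So $G\lesssim\beta_n$ near $(\alpha,p)$, which proves continuity there. Sublevel sets are bounded by Lemma 2.1(c) and by (2.1) applied at $p_6$.

Finally let $p$ escape. Around $p_n$, the pair $(\log x,\log y)$ parametrizes the sheet $z\sim xy$ of $U$ over a polydisc whose radius tends to infinity with $n$. The error in (2.1) is bounded and pluriharmonic, so its gradient at the centre tends to $0$. Hence $dG\neq0$ at $p_n$ for large $n$, and therefore at $p$. ∎

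## 3. Admissible curves

A nonconstant real entire map $\varphi:\mathbb C\to\Omega$ is *admissible* for $\alpha$ if each $x_n\circ\varphi$, $n\ge-1$, is either constant or takes values in $[-2,2]$ only on $\mathbb R$. In that case $\varphi^n$ is admissible for $\alpha_n$. Admissibility is preserved by real affine reparametrization. By Hurwitz's theorem it passes to nonconstant limits of pairs $(\alpha,\varphi)$.

There are two basic examples, both admissible for every frequency. The first is $\Gamma$, by (Q2).

The second is the *conic* $S\cap\{x=2\cos\vartheta\}$, where $0<\vartheta<\pi$. Let $\mathsf R_t$ be the rotation matrix. Let $\mathsf D=\operatorname{diag}(\delta,1/\delta)$, $\delta>1$, have trace $\varrho=(4+\lambda^2/\sin^2\vartheta)^{1/2}$. The conic is parametrized by
$$t\mapsto p(\mathsf R_\vartheta,\mathsf D\mathsf R_t)=(2\cos\vartheta,\ \varrho\cos t,\ \varrho\cos(t+\vartheta)),$$
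and real $t$ give all its real points. For nonreal $t$, the Möbius map $\mathsf R_t$ sends the closed upper or lower half-plane into its interior. So does every positive word in $\mathsf R_\vartheta$ and $\mathsf D\mathsf R_t$ that contains the second letter. Such a word has an attracting fixed point, so its trace is not in $[-2,2]$.

For admissible $\varphi$ put $u_\varphi=G_\alpha\circ\varphi$ and $K(\varphi)=\{u_\varphi=0\}$. The function $u_\varphi$ is continuous, nonnegative, and harmonic where it is positive. Hence it is subharmonic. Let $\mu_\varphi$ be its Riesz measure.

**Lemma 3.1.**

(a) $K(\varphi)=\operatorname{supp}\mu_\varphi$ is a subset of $\mathbb R$ without isolated points.

(b) If $\zeta\in\mathbb R$ and $\varphi^8(\zeta)\notin U$, then $\varphi'(\zeta)\ne0$.

(c) The set $\mathcal F$ of admissible pairs $(\alpha,\varphi)$ with $\varphi^8(0)\notin U$ and $|\varphi'(0)|=1$ is compact. So is its subset $\mathcal F_0$ defined by $0\in K(\varphi)$.

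*Proof.* (a) By Liouville's theorem and Lemma 2.2, $u=u_\varphi$ is unbounded. By symmetry and continuity it is positive at some point of the upper half-plane, and there $x_n\circ\varphi\to\infty$. So for large $n$ these functions omit $[-2,2]$ on the half-plane. By Montel's theorem they tend to $\infty$ throughout it. Non-escaping orbits in $\Omega$ are bounded, so $K(\varphi)\subset\mathbb R$. The minimum principle gives $K(\varphi)=\operatorname{supp}\mu_\varphi$. The measure has no atoms because $u$ is finite.

(b) By Lemma 2.1(b), $|x_n(\varphi(\zeta))|<2$ for $n=5$ or $n=6$. If this $x_n\circ\varphi$ were constant, $\varphi^6$ would avoid $U$ and $\varphi$ would be bounded. If it had a critical point at $\zeta$, it would take values in $(-2,2)$ off $\mathbb R$.

(c) In the upper half-plane, $u$ has a Herglotz representation
$$u(\xi+iy)=cy+\int\frac{y\,dm(t)}{(\xi-t)^2+y^2}.$$
Thus the integral of $u$ over $|\zeta|<R$ is at most $C_Ru(i)$. By the sub-mean value inequality, $u\le C_R'u(i)$ on $|\zeta|\le R$. Applying this to $u(y\,\cdot)$ shows that $u(iy)$ is unbounded in $y>0$.

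Fix $C_0>\sup_{\mathbb A\times X}G$. By the bound just proved and Lemma 2.2, the admissible pairs with $\varphi^8(0)\notin U$ and $u(i)=C_0$ form a normal family. Their limits are nonconstant, since $u(0)<u(i)$. So this family is compact. By (b), $\varphi'(0)$ does not vanish on it, and $\mathcal F$ is its continuous image under rescaling. ∎

Convergence of admissible pairs implies locally uniform convergence of $u_\varphi$, hence weak convergence of $\mu_\varphi$. Consequently:

**(F0)** If admissible pairs $(\alpha^{(j)},\varphi_j)$ converge to an admissible pair $(\alpha,\varphi)$, then each point of $K(\varphi)$ is a limit of points of $K(\varphi_j)$.

Compactness now gives the following bounds, with constants depending on $R>0$.

**(F1)** On $\mathcal F$, the map $\varphi$ and each of its derivatives are bounded on $|\zeta|\le R$, and $|\varphi'|\asymp1$ on $K(\varphi)\cap[-R,R]$.

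**(F2)** On $\mathcal F_0$, $\mu_\varphi([-R,R])\asymp1$.

**(F3)** On $\mathcal F$, $u_\varphi(\zeta)\asymp1$ whenever $|\zeta|\le R$ and $\operatorname{dist}(\zeta,K(\varphi))\ge1/R$.

For real $\zeta$ with $\varphi^{n+8}(\zeta)\notin U$, let $\Lambda_n(\zeta)=|(\varphi^n)'(\zeta)|$ and define the *zoom*
$$\varphi_{n,\zeta}(t)=\varphi^n\big(\zeta+t/\Lambda_n(\zeta)\big).$$
With frequency $\alpha_n$ it lies in $\mathcal F$, and it lies in $\mathcal F_0$ if $\zeta\in K(\varphi)$. Its potential is $\beta_n^{-1}u_\varphi(\zeta+t/\Lambda_n)$.

**Lemma 3.2.** If $\zeta\in\mathbb R$, $n\le m$ and $\varphi^{m+8}(\zeta)\notin U$, then $c\,2^{(m-n)/2}\le\Lambda_m/\Lambda_n\le C^{m-n}$.

*Proof.* The maps $f_a^{\pm1}$ have bounded derivatives on $X$, so $\Lambda_{k+1}\asymp\Lambda_k$. By (F3), $u_\varphi(\zeta+i/\Lambda_k)\asymp1/q_k$. If $\Lambda_m\ge\Lambda_n$, Harnack's inequality in the half-plane gives $q_m/q_n\lesssim\Lambda_m/\Lambda_n$. If $\Lambda_m<\Lambda_n$, then (F1) at time $m$ gives $u_\varphi(\zeta+i/\Lambda_n)\lesssim1/q_m$. In that case $m-n$ is bounded and the claim is trivial. ∎

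## 4. Stable curves

Let $\mathcal K$ be the compact set of pairs $(\alpha,p)$ with $p\in\Omega$ real and non-escaping.

**Lemma 4.1.** For $(\alpha,p)\in\mathcal K$ there is a real entire curve $\psi=\psi_p:\mathbb C\to S$ with $\psi(0)=p$ and $|\psi'(0)|=1$ such that, with $\kappa_n=|(\psi^n)'(0)|$:

(a) $\kappa_m\lesssim2^{-(m-n)/2}\kappa_n$ for $m\ge n$;

(b) the curves $\sigma\mapsto\psi^n(\sigma/\kappa_n)$ are bounded on compact sets, uniformly in $n,\alpha,p$.

Properties (a) and (b), with any constants, determine $\psi$ up to $\sigma\mapsto-\sigma$. The curve $\iota\psi$ is admissible for every frequency. At least one of the first two coordinates of $\psi$ is transcendental.

We call $\psi_p$ the *stable curve* of $p$.

*Proof.* *Existence.* There are arbitrarily large $m$ with $|x_m|<2$. Take the conic through $\iota p_m$ and apply $f_{a_m},f_{a_{m-1}},\dots,f_{a_1}$ in this order. The successive images are admissible and pass through $\iota p_{m-1},\dots,\iota p_0$.

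Since $\iota p_0\notin U$, Lemmas 3.1 and 3.2 apply to the images through $\iota p_n$ for $n\ge8$. The last eight steps change only the constants. Let $\iota\psi_{[m]}$ be the last image, affinely reparametrized to pass through $\iota p$ at $0$ with unit speed. Then $\psi_{[m]}$ satisfies (a) and (b) up to time $m$. Any limit $\psi$ as $m\to\infty$ satisfies (a) and (b), and $\iota\psi$ is admissible for every frequency.

*Uniqueness.* Since $\omega$ is invariant, any two tangent vectors whose images tend to $0$ are parallel. So we may assume that two candidates have the same velocity at $0$. Suppose their Taylor series first differ at order $k\ge2$. The difference $v$ of these coefficients is tangent to $S$, and $|Df^nv|\lesssim\kappa_n^k$ by Cauchy's estimate. Thus $v=c\,\psi'(0)$ with $|c|\kappa_n\lesssim\kappa_n^k$, and so $v=0$.

*Transcendence.* For $n\ge8$, the curve $\iota\psi^n(\cdot/\kappa_n)$ lies in $\mathcal F$ with frequency $[a_n,\dots,a_1,1,1,\dots]$. By (F3) and Lemma 2.2,
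$$\log\big(2+|\psi(i/\kappa_n)|\big)\gtrsim G_{[1,1,\dots]}\big(\iota\psi(i/\kappa_n)\big)\gtrsim2^{n/2}.$$
Since $1/\kappa_n\le C^n$, the curve $\psi$ does not have polynomial growth. By the equation of $S$, its first two coordinates cannot both be polynomials. ∎

We record four consequences.

**(S1)** Up to orientation, $\psi_p$ depends continuously on $(\alpha,p)\in\mathcal K$, and $\psi^n_p(\cdot/\kappa_n)$ is the stable curve of $p_n$. Both facts follow from the uniform bounds and uniqueness.

**(S2)** For $\sigma$ in a bounded subset of $\mathbb R$,
$$|\psi^n(\sigma)-p_n|\lesssim\kappa_n,\qquad|(\psi^n)'(\sigma)-(\psi^n)'(0)|\lesssim\kappa_n^2,\qquad|(\psi^n)'(\sigma)|\asymp\kappa_n.$$
The first two estimates follow from (b). They give the third for large $n$, and pulling back boundedly many steps gives it for all $n$. If $\psi(\sigma)\in\Omega$, this point does not escape. By uniqueness, its stable curve is an affine reparametrization of $\psi$.

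**(S3)** Let $\varphi$ be admissible and $\zeta\in K(\varphi)$. Then $\psi_{\varphi(\zeta)}$ is transversal to $\varphi$, because $\varphi'(\zeta)$ is expanded. The angle is bounded below, by compactness of $\mathcal F_0$. Invariance of $\omega$ therefore gives $\kappa_n\Lambda_n(\zeta)\asymp\Lambda_0(\zeta)$.

**(S4)** Let $n_j\to\infty$ and $\zeta_j\in K(\varphi)$. Pass to a subsequence along which the zooms $\varphi_{n_j+k,\zeta_j}$ converge in $\mathcal F_0$ for every $k\in\mathbb Z$. We call the limit $\hat\varphi$ for $k=0$ an *unstable curve*, and the limits for $k\le0$ its *backward zooms*.

The shifted digits converge to a two-sided sequence $(a_k)_{k\in\mathbb Z}$. Put $\alpha^*=[a_0,a_{-1},\dots]$. The full orbit of $\hat\varphi(0)$ lies in $\Omega\setminus U$, so $(\alpha^*,\iota\hat\varphi(0))\in\mathcal K$. By (F1), Lemma 3.2 and uniqueness, $\iota\hat\varphi$ is the stable curve of this point. In particular, the digits and $\hat\varphi(0)$ determine $\hat\varphi$ up to orientation.

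Call $\zeta,\zeta'\in K(\varphi)$ *related* if $\varphi(\zeta')=\psi(\sigma)$ for $\psi=\psi_{\varphi(\zeta)}$ and some real $\sigma$. This relation is symmetric by (S2). By (S4), the zooms at two related points have difference tending to $0$, up to orientation. Together with (S2) and the invariance of $\omega$, this gives
$$\Delta(\zeta,\zeta'):=\lim_n\log\frac{\Lambda_n(\zeta')}{\Lambda_n(\zeta)}=\log\left|\frac{\omega(\varphi'(\zeta'),\psi'(\sigma))}{\omega(\varphi'(\zeta),\psi'(0))}\right|. \tag{4.1}$$

We now return to the operator. By (Q2), for nonreal $E$,
$$L(E):=u_\Gamma(E)=\int\log|E-t|\,d\mathcal N(t).$$
Hence $\mu_\Gamma=\mathcal N$ and $K(\Gamma)=\Sigma$. For $E\in\Sigma$ put $r_n(E)=1/|(\Gamma^n)'(E)|$. By (F2), for each fixed $R>0$,
$$\mathcal N\big([E-Rr_n(E),\,E+Rr_n(E)]\big)\asymp1/q_n. \tag{4.2}$$

**Lemma 4.2.** For every admissible $\varphi$, the set $K(\varphi)$ contains no interval.

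*Proof.* Suppose $\zeta$ is an interior point of $K(\varphi)$ in $\mathbb R$. By Picard's theorem, one of the first two coordinates of $\psi_{\varphi(\zeta)}$ is transcendental and takes the value $2$ or $-2$. By admissibility it does so at a real point. So for $j=0$ or $j=1$, the real curve $\psi^j_{\varphi(\zeta)}$ meets one of the four lines forming $S\cap\{x=\pm2\}$.

Each of these lines is obtained from $\Gamma$ by changing the signs of the matrices. It is therefore admissible for $\alpha_j$, with $K=\Sigma_{\alpha_j}$. By (S2) and (S3) the intersection is transversal. So it persists for $\zeta'$ near $\zeta$, at a parameter $E(\zeta')\in\Sigma_{\alpha_j}$ depending continuously on $\zeta'$. By (Q1) this parameter is constant.

Thus a real arc of $\varphi^j$ lies on a single real stable curve. But all such intersections are transversal, so there are only countably many. ∎

## 5. Intersections and bounded covariation

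Let $\mathcal G\subset\mathcal F_0$ be the closure of the set of zooms $\Gamma_{n,E}$, for all $\alpha\in\mathbb A$, $n\ge0$ and $E\in\Sigma_\alpha$. It is compact. By (F0), it contains the zooms of its elements at points of $K$.

**Proposition 5.1.** For each $\eta\in(0,1)$ there is $R$ with the following property. If $(\alpha,\varphi)\in\mathcal G$ and $(\alpha,p)\in\mathcal K$, then $\varphi(\zeta)=\psi_p(\sigma)$ for some real $\zeta,\sigma$ with $|\zeta|\le\eta$ and $|\sigma|\le R$.

*Proof.* The curves $\Gamma^n$ remain admissible when the digits after $a_n$ are changed. So by (F0), $\varphi$ is a limit of zooms of $\Gamma$ whose shifted frequency is exactly $\alpha$. We may therefore assume that $\varphi=\Gamma_{n,E}$ for a frequency $\hat\alpha$ with $\hat\alpha_n=\alpha$.

We work in the universal cover of $SL_2(\mathbb R)$. Its rotation number is normalized by $\operatorname{rot}\mathsf R_t=t$. It is continuous and conjugation invariant. We have $\operatorname{tr}=2\cos(\operatorname{rot})$ where $|\operatorname{tr}|\le2$, and $\operatorname{rot}\in\pi\mathbb Z$ elsewhere. An element with rotation number $\vartheta\notin\pi\mathbb Z$ is conjugate to $\mathsf R_\vartheta$. The central element $\mathsf Z=\mathsf R_{2\pi}$ adds $2\pi$ to rotation numbers.

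*Rotation along $\varphi$.* Write $\varphi(\zeta)=p(A(\zeta),B(\zeta))$, where $A,B$ are continuous lifts of $W_{n-1},W_n$. By (F1), their traces cross $[-2,2]$ boundedly often on $[-\eta,\eta]$. Hence $\operatorname{rot}A$ and $\operatorname{rot}B$ vary by $O(1)$ there.

Define words $w_{-1}=A$, $w_0=B$ and $w_{m+1}=w_{m-1}w_m^{a_{m+1}}$, using the digits of $\alpha$. The word $w_m$ has $q_m=q_m(\alpha)$ letters $B$ and $h_m$ letters $A$, where $h_m/q_m\to\alpha$. We have $q_{n+m}(\hat\alpha)\ge q_n(\hat\alpha)q_m$. So by (Q2) and (4.2), for large $m$, the values of $\operatorname{rot}w_m$ on $[-\eta,\eta]$ cover an interval $I_m$ of length $cq_m$. Here $c=c(\eta)\in(0,1)$.

*Rotation along the conic.* Take a large $m$ with $x_m(p)=2\cos\vartheta$, where $0<\vartheta<\pi$. Solve the recursion backwards from $(w_{m-1},w_m)=(\mathsf D\mathsf R_t,\mathsf R_\vartheta)$ to obtain an initial pair $(A_t,B_t)$. The curve $t\mapsto p(A_t,B_t)$ is the curve $\psi_{[m]}$ of Lemma 4.1, up to a real affine change of parameter.

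Since $w_{k-1}=w_{k+1}w_k^{-a_{k+1}}$, the lifted circle maps $w_k$ are monotone in $t$, in alternating directions. Therefore
$$\Theta(t)=\operatorname{rot}A_t-\operatorname{rot}B_t$$
is monotone, and it varies at least as much as either term.

*Many intersections.* The multiples of $\alpha$ are dense modulo $1$, uniformly over the compact set $\mathbb A$. So there is $k_0=k_0(\eta)$ such that, for large $m$, any $k_0$ consecutive integers include a $k$ with
$$\vartheta+2\pi(kh_m+lq_m)\in I_m\quad\text{for some }l\in\mathbb Z.$$
Here $l=\text{const}-kh_m/q_m+O(1)$, where the constant does not depend on $k$. Choose $\zeta_k\in[-\eta,\eta]$ at which $\operatorname{rot}w_m$ takes this value.

For the initial pair $(A(\zeta_k)\mathsf Z^{-k},B(\zeta_k)\mathsf Z^{-l})$ we then have $\operatorname{rot}w_m=\vartheta$. Conjugate so that $w_m=\mathsf R_\vartheta$. By the Cartan decomposition, a further conjugation by a rotation gives $w_{m-1}=\operatorname{diag}(\delta',1/\delta')\,\mathsf R_{t_k}$ with $\delta'\ge1$ and $t_k\in\mathbb R$. The equation of $S$ forces the diagonal factor to be $\mathsf D$.

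Thus this initial pair is conjugate to $(A_{t_k},B_{t_k})$. It follows that $\varphi(\zeta_k)=p(A_{t_k},B_{t_k})$ and
$$\Theta(t_k)=\text{const}-2\pi(1+h_m/q_m)k+O(1).$$
So every open interval of some fixed length $C_1=C_1(\eta)$ contains one of the values $\Theta(t_k)$.

*A nearby intersection.* Fix an integer $J$ with $\pi(J-2)>C_1$. By Picard's theorem, one of the first two coordinates of $\psi_p$ is transcendental and takes the value $0$ or the value $1$ infinitely often. By admissibility it does so at real points, and simply. By (S1) and compactness of $\mathcal K$, there is a uniform $R$ such that one of the two coordinates has $J$ such simple solutions, for one value, in $(-R,R)$. The same then holds for $\psi_{[m]}$ with $m$ large.

The corresponding rotation number is monotone, so it takes distinct values at these $J$ points. Hence $\Theta$ varies by at least $\pi(J-2)$ over $|\sigma|\le R$, and one of the $t_k$ lies in this range. Let $m\to\infty$. ∎

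By Lemma 4.2 and compactness, there is $c_0>0$ such that, on $\mathcal F_0$, $u_\varphi$ exceeds $c_0$ somewhere in $(0,1)$ and somewhere in $(-1,0)$. Let $\mathcal Q_n=\mathcal Q_n(\alpha)$ be the set of components of $\{E\in\mathbb R:L(E)<c_0\beta_n\}$ that meet $\Sigma$. We call them *pieces of level $n$*. These covers of $\Sigma$ are nested.

If $E\in\Sigma\cap Q$ and $Q\in\mathcal Q_n$, then by (F1) and the choice of $c_0$,
$$[E-cr_n(E),\,E+cr_n(E)]\subset Q\subset[E-r_n(E),\,E+r_n(E)].$$
Therefore
$$|Q|\asymp r_n(E),\qquad\mathcal N(Q)\asymp1/q_n,\qquad\#\mathcal Q_n\asymp q_n. \tag{5.1}$$
By (F1), the part of $\Sigma$ within $O(r_n(E))$ of $E$ lies in boundedly many pieces of level $n$, all of comparable length. For a piece $I$, let $I|_k$ be the piece of level $k$ containing it.

**Proposition 5.2 (bounded covariation).** Suppose that $\alpha_n=\alpha'_{n'}$, $Q\in\mathcal Q_n(\alpha)$, $Q'\in\mathcal Q_{n'}(\alpha')$ and $m\ge0$. There is a map $I\mapsto I'$, from the pieces of level $n+m$ in $Q$ to those of level $n'+m$ in $Q'$, which is at most $C$-to-one and satisfies
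$$\frac{\big|I|_{n+k}\big|}{|Q|}\asymp\frac{\big|I'|_{n'+k}\big|}{|Q'|}\qquad(0\le k\le m).$$

*Proof.* Choose $E\in I\cap\Sigma_\alpha$. By Proposition 5.1 there is $E'\in Q'$ such that $\Gamma^{n'}(E')$ lies on the stable curve of $\Gamma^n(E)$, at a bounded parameter. Here primed energies are iterated with $\alpha'$. Then $E'\in\Sigma_{\alpha'}$, and we let $I'$ be the piece containing it. By (S2), (S3) and (5.1), both ratios are comparable to $\kappa_k$.

Suppose that $I_1'=I_2'$. By (S2), (F1) and Lemma 3.2,
$$|\Gamma^{n+k}(E_1)-\Gamma^{n+k}(E_2)|\lesssim2^{-k/2}+2^{-(m-k)/2}.$$
Put $t_k=|E_1-E_2|/r_{n+k}(E_1)$, so that $t_{k+1}\lesssim t_k$. By (F1) there is $\rho>0$ such that the left side is at least $t_k/2$ whenever $t_k\le\rho$. So for a fixed large $k_0$ and $k_0\le k\le m-k_0$, the inequality $t_k\le\rho$ implies $t_{k+1}\le\rho$.

Hence $t_{k_0}\le\rho$ forces $|E_1-E_2|\lesssim r_{n+m}(E_1)$, which leaves boundedly many choices of $I_2$. Finally, $Q$ can be cut into boundedly many intervals, within each of which $t_{k_0}\le\rho$ holds automatically. ∎

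## 6. The expansion rate is not uniform

We first show that the stable directions are never analytic along an admissible curve.

**Lemma 6.1.** Let $\varphi$ be admissible and $\zeta_0\in K(\varphi)$. There is no nonvanishing holomorphic field $J(\zeta)\in T_{\varphi(\zeta)}S$ near $\zeta_0$ that is parallel to $\psi'_{\varphi(\zeta)}(0)$ for all $\zeta\in K(\varphi)$ near $\zeta_0$.

*Proof.* Suppose $J$ exists, and normalize it by $\omega(\varphi',J)=1$. Constants in this proof may depend on $\varphi$ and $J$. The function $g=\partial G_\alpha(J)$ is holomorphic off $K=K(\varphi)$. We claim that it tends to $0$ at $K$.

Take $v\in K$ near $\zeta_0$ and write $\Lambda_k=\Lambda_k(v)$. By compactness, for a small fixed $\rho$, there are holomorphic tangent fields $\nu_k$ along $\varphi^k$ on $|\zeta-v|<\rho/\Lambda_k$ with
$$\nu_0=J,\qquad\omega((\varphi^k)',\nu_k)=1,\qquad|\nu_k|\lesssim1/\Lambda_k.$$
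By invariance of $\omega$, on the common domain we have
$$Df_{a_{k+1}}\nu_k=\nu_{k+1}+b_k\,(\varphi^{k+1})',\qquad|b_k|\lesssim\Lambda_k^{-2}.$$
So for a smaller fixed $\rho'$, on the disc $|\zeta-v|<\rho'/\Lambda_m$,
$$Df^mJ=\nu_m+B_m(\varphi^m)',\qquad B_m=\sum_{k<m}b_k.$$
Cauchy's estimate gives $|B_m'|\lesssim\sum_k\Lambda_k^{-1}\lesssim1$. Since $J(v)$ is a stable vector, (S3) gives $|B_m(v)|\lesssim\Lambda_m^{-2}$. Therefore $|Df^mJ|\lesssim1$ on this disc.

Now let $\zeta\notin K$ be near $\zeta_0$, and let $v$ be a nearest point of $K$. Take the largest $m$ with $|\zeta-v|\Lambda_m<\rho'$. By (F1) and (F3), the pair $(\alpha_m,\varphi^m(\zeta))$ lies in a fixed compact set of escaping pairs, on which $\partial G$ is bounded. Thus
$$|g(\zeta)|=\beta_m\,|\partial G_{\alpha_m}(Df^mJ(\zeta))|\lesssim\beta_m.$$
Since $m\to\infty$ as $\zeta$ approaches $K$, the claim follows.

By Radó's theorem, $g$ extended by $0$ on $K$ is holomorphic. Its zeros are not isolated, so $g\equiv0$.

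By Lemmas 3.1(a) and 4.2, $K$ has a bounded gap arbitrarily near $\zeta_0$. Consider a maximum of $u_\varphi$ on this gap. Since $u_\varphi(\bar\zeta)=u_\varphi(\zeta)$, we have $\partial G_\alpha(\varphi')=0$ there. We also have $\partial G_\alpha(J)=0$. So $dG_\alpha$ vanishes at an escaping point, contradicting Lemma 2.2. ∎

**Proposition 6.2.** Let $\varphi$ be an unstable curve whose backward zooms lie in $\mathcal G$. Then $K(\varphi)$ contains a related pair with $\Delta\neq0$.

*Proof.* Assume that $\Delta=0$ for all related pairs. Let $\psi=\psi_{\varphi(0)}$. We shall contradict Lemma 6.1 for the curve $\iota\psi$ and the reversed frequency $\alpha^*$. Write $K^*=K(\iota\psi)$ for this frequency. Constants may depend on $\varphi$ and on the points chosen below, but not on $n$.

**Step 1: the set $\mathcal H=\{s\in\mathbb R:\psi(s)\in\varphi(\mathbb R)\}$ is a dense subset of $K^*$.**

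By (S4) and (S2) we have $\mathcal H\subset K^*$. For $s\in\mathcal H$, the $\alpha^*$-stable direction at $\iota\psi(s)$ is tangent to $\iota\varphi$.

Let $s\in K^*$. The whole backward orbit of $\psi(s)$ lies in $\Omega$, and its forward orbit is bounded. Apply Proposition 5.1 at time $-n$ to this orbit and the backward zoom of $\varphi$. Then push the intersection forward to time $0$. By Lemma 4.1(a), (S1) and (S2), we obtain a point of $\mathcal H$ within $O(2^{-n/2})$ of $s$.

**Step 2: four nearby curves.**

Fix distinct $s_0=0,s_1,s_2,s_3\in\mathcal H$. Write $\psi(s_i)=\varphi(\zeta_i)$ with $\zeta_0=0$. By (4.1) and our assumption, there are signs $e_i$, with $e_0=1$, such that
$$\omega(e_i\varphi'(\zeta_i),\psi'(s_i))=c_*\ne0\qquad(0\le i\le3).$$
Put $\varepsilon_n=1/\Lambda_n(0)\asymp\kappa_n$ and
$$\Phi_{n,i}(t)=\varphi^n(\zeta_i+e_i\varepsilon_nt).$$
Then $\Phi_{n,i}-\Phi_{n,0}\to0$ locally uniformly. Indeed, $\Lambda_n(\zeta_i)/\Lambda_n(0)\to1$, so (S4) gives this up to orientation, and the choice of the signs $e_i$ fixes the orientation.

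Let $Y_n^k$ be the $k$-th divided difference of $\Phi_{n,0},\dots,\Phi_{n,k}$ at the nodes $\varepsilon_ns_0,\dots,\varepsilon_ns_k$. Let $\|\cdot\|_R$ be the supremum norm on $|t|<R$. In Steps 3 and 4 we prove, by induction on $k$, that
$$\sup_n\|Y_n^k\|_1<\infty\qquad(k=1,2,3). \tag{6.1}$$

**Step 3: constraints on $Y_n^k$.**

Assume (6.1) for the orders below $k$. Work in the Banach space of bounded holomorphic maps from the unit disc to $\mathbb C^3$. Let $\Xi_n$ be holomorphic maps, uniformly bounded on balls of fixed radius about $\Phi_{n,0}$. Then the $k$-th divided difference of the values $\Xi_n(\Phi_{n,i})$ equals
$$D\Xi_n(\Phi_{n,0})Y_n^k+o(\|Y_n^k\|_1)+O(1), \tag{6.2}$$
and the term $O(1)$ is absent if $k=1$.

To see this, let $\Pi_n$ be the polynomial of degree less than $k$ interpolating the first $k$ curves. Its coefficients are bounded by the induction hypothesis. So $\Xi_n\circ\Pi_n$ is bounded on a fixed disc and has bounded divided differences. It is constant if $k=1$. Moreover
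$$\Phi_{n,k}=\Pi_n(\varepsilon_ns_k)+Y_n^k\prod_{i<k}\varepsilon_n(s_k-s_i).$$
Integrating $D\Xi_n$ along the segment from $\Pi_n(\varepsilon_ns_k)$ to $\Phi_{n,k}$ gives (6.2), since both endpoints are within $o(1)$ of $\Phi_{n,0}$.

We use four properties of the curves.

(i) Given $R$, choose $j$ with $R\varepsilon_{n+j}\le\varepsilon_n$ for all $n$. The curve $\Phi_{n+j,i}$ is the image of $\Phi_{n,i}(t\varepsilon_{n+j}/\varepsilon_n)$ under $j$ trace maps. So (6.2) gives $\|Y^k_{n+j}\|_R\le C_R(1+\|Y_n^k\|_1)$.

(ii) The points $\Phi_{n,i}(0)$ are the values at the nodes of the locally bounded maps $\psi^n(\cdot/\varepsilon_n)$. Hence $Y_n^k(0)=O(1)$, and $Y_n^1(0)=(\psi^n)'(0)/\varepsilon_n+o(1)$.

(iii) All the curves $\Phi_{n,i}$ satisfy the equation of $S$.

(iv) Let $v\in K(\Phi_{n,0})$ lie in a small fixed neighbourhood of $0$, and let $\chi$ be the stable curve of $\Phi_{n,0}(v)$. By (S3), every curve $\Phi$ in $S$ near $\Phi_{n,0}$ has a unique intersection $\Phi(t)=\chi(\sigma)$ with $(t,\sigma)$ near $(v,0)$. Define
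$$\sigma_{n,v}(\Phi)=\sigma,\qquad h_{n,v}(\Phi)=\omega(\Phi'(t),\chi'(\sigma)).$$
Extend these functionals to curves in $\mathbb C^3$ using a fixed holomorphic retraction onto $S$, defined near $X\cap\mathbb R^3$. By the implicit function theorem they satisfy the hypothesis of (6.2). We claim that, for large $n$,
$$h_{n,v}(\Phi_{n,i})=h_{n,v}(\Phi_{n,0}),\qquad\sigma_{n,v}(\Phi_{n,1})=O(\varepsilon_n). \tag{6.3}$$

These intersections are real, so they correspond to related pairs in $K(\varphi)$. By (4.1), the two values of $h_{n,v}$ have the same modulus. They are real, close to each other and bounded away from $0$, so they are equal.

For the second claim, follow the point $\varphi(\varepsilon_nv)$ from a fixed large time $n_0$ to time $n$. At each time $l$ in this range, its stable curve has a local intersection with $\Phi_{l,1}$, at a small displacement. One step multiplies the displacement by a bounded factor. By local uniqueness, each intersection is therefore mapped to the next. By (S3) and (F1), the stable parameter is multiplied in total by a factor comparable to $\varepsilon_n/\varepsilon_{n_0}$. This proves (6.3).

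**Step 4: proof of (6.1).**

Suppose that $\|Y_n^k\|_1$ is unbounded, and consider the times at which it reaches a new maximum. By (i), along a subsequence of these times, $Y_n^k/\|Y_n^k\|_1$ converges to a nonzero entire map $Y$. We may also assume that $\Phi_{n,0}\to\Phi$ in $\mathcal F_0$. By (ii), $Y(0)=0$. By (iii) and (6.2), $Y$ is tangent to $S$ along $\Phi$.

Choose holomorphic coordinates $(t,y)$ on $S$ near $\Phi(0)$ with $\Phi(t)=(t,0)$ and $\omega=\pm dt\wedge dy$. In these coordinates write $Y=(A,F)$. For $v\in K(\Phi)$ near $0$, rescale the stable curve of $\Phi(v)$ so that it reads
$$\chi(\sigma)=\big(v+\tau\sigma+O(\sigma^2),\ \sigma+\tfrac12w\sigma^2+O(\sigma^3)\big),\qquad\tau=\tau(v),\ w=w(v).$$
For small $\delta$, the curve $(t+\delta A(t),\delta F(t))$ meets $\chi$ at $\sigma=\delta F(v)+O(\delta^2)$. At that point, $dt\wedge dy$ evaluated on the two velocities is
$$1+\delta\,(A'+wF-\tau F')(v)+O(\delta^2).$$
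By (F0), $v$ is a limit of points of $K(\Phi_{n,0})$. So (6.2) and (6.3) give
$$A'+wF-\tau F'=0\quad\text{on }K(\Phi)\text{ near }0. \tag{6.4}$$
If $F\equiv0$, then $A'\equiv0$ because $0$ is not isolated in $K(\Phi)$. Since $A(0)=0$, this would give $Y\equiv0$. Hence $F\not\equiv0$.

For $k=1$, the second part of (6.3) together with (6.2) gives $F=0$ on $K(\Phi)$ near $0$. This is a contradiction.

For $k=2,3$, we may also assume that $Y_n^1$ converges. As (6.2) has no $O(1)$ term at order one, the limit is a tangent field $(A_1,F_1)$ satisfying (6.4). By (ii) and (S3), $F_1(0)\ne0$. Since $F(0)=0$ and $F\not\equiv0$, the Wronskian $F'F_1-FF_1'$ is not identically zero. Eliminating $w$ from the two equations (6.4) gives
$$\tau=\frac{A'F_1-FA_1'}{F'F_1-FF_1'}$$
at the points of $K(\Phi)$ near $0$ where the denominator does not vanish. Near any such point, the stable direction $(\tau,1)$ therefore extends holomorphically. This contradicts Lemma 6.1 and proves (6.1).

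**Step 5: the unstable direction is analytic along $\psi$.**

For a small fixed $\rho$, choose holomorphic tangent fields $\nu_n$ along $\psi^n$ on $|s|<\rho/\varepsilon_n$, with $\omega(\nu_n,(\psi^n)')=1$ and $|\nu_n|\lesssim1/\varepsilon_n$. As before,
$$Df_{a_{n+1}}\nu_n=\nu_{n+1}+b_n(\psi^{n+1})',\qquad|b_n|\lesssim\varepsilon_n^{-2}.$$
By Cauchy's estimate, the third divided differences of $b_n$ are $O(\varepsilon_n)$, uniformly for nodes in a small fixed disc $\mathbb D_0$ about $0$.

For $s\in\mathcal H\cap\mathbb D_0$, let $\mathbf u(s)$ be the tangent vector to $\varphi$ at $\psi(s)$ with $\omega(\mathbf u(s),\psi'(s))=1$. Write
$$Df^n\mathbf u=\nu_n+m_n(\psi^n)',\qquad\text{so that}\quad m_{n+1}=m_n+b_n.$$
Take the points $s_i$ of Step 2 in $\mathbb D_0$. Then
$$c_*\varepsilon_n^2\,m_n(s_i)=\omega\big(\varepsilon_n\nu_n(s_i),\Phi_{n,i}'(0)\big).$$
As a function of $\varepsilon_ns$, the covector $\omega(\varepsilon_n\nu_n(s),\cdot)$ extends to a bounded holomorphic covector on $\mathbb C^3$, over a fixed disc. By (6.1) and the Leibniz rule, the right side has bounded third divided difference at the nodes $\varepsilon_ns_i$. Returning to the nodes $s_i$, we get $m_n[s_0,s_1,s_2,s_3]=O(\varepsilon_n)\to0$. Hence
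$$m_0[s_0,s_1,s_2,s_3]=-\sum_{n\ge0}b_n[s_0,s_1,s_2,s_3].$$

Keep $s_0,s_1,s_2$ fixed. The right side is holomorphic in $s_3\in\mathbb D_0$. By Newton's interpolation formula, $m_0$ agrees on $\mathcal H\cap\mathbb D_0$ with a holomorphic function. So $\mathbf u=\nu_0+m_0\psi'$ extends to a nonvanishing holomorphic field on $\mathbb D_0$.

By Step 1 and (S1), the field $D\iota(\mathbf u)$ spans the $\alpha^*$-stable direction at every point of $K^*\cap\mathbb D_0$. This contradicts Lemma 6.1. ∎

**Corollary 6.3.** For every $A>1$ there is $m$ such that each $Q\in\mathcal Q_n$, for any $n$, contains two pieces $I,I'$ of a common level at most $n+m$ with $|I|\ge A|I'|$.

*Proof.* Fix $\varphi\in\mathcal G$ and $\eta>0$. We first show that $\Delta$ is unbounded on related pairs in $(-\eta,\eta)$. Suppose instead that its supremum $\Delta_*$ is finite, and take pairs with $\Delta(\zeta_j,\zeta_j')\to\Delta_*$.

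Choose $n_j\to\infty$ so fast that:

- $\log\big(\Lambda_{n_j}(\zeta_j')/\Lambda_{n_j}(\zeta_j)\big)\to\Delta_*$;
- the zooms $\phi_j,\tilde\phi_j$ at time $n_j$ at these two points, suitably oriented, have difference tending to $0$;
- their parameter windows $|t|\le j$ correspond to subsets of $(-\eta,\eta)$.

Along a subsequence, both zooms converge to one unstable curve with backward zooms in $\mathcal G$. By Proposition 6.2 and the antisymmetry of $\Delta$, this curve has a related pair $v,v'$ with $\Delta(v,v')=\delta>0$.

By (F0), choose $v_j\in K(\phi_j)$ tending to $v$. By (S1) and transversality, the stable curve of $\phi_j(v_j)$ meets $\tilde\phi_j$ at a real parameter $v_j'\to v'$. The corresponding points of $K(\varphi)\cap(-\eta,\eta)$ are related. By (4.1), their value of $\Delta$ tends to $\Delta_*+\delta$, a contradiction.

Thus for any $A'$ there are $k$ and $\zeta,\zeta'\in K(\varphi)\cap(-\eta,\eta)$ with $\Lambda_k(\zeta')>A'\Lambda_k(\zeta)$. By (F0), the same $k$ works in a neighbourhood of $\varphi$ in $\mathcal G$. By compactness, $k$ can be bounded uniformly. Apply this to $\Gamma_{n,E}$ with $E\in Q\cap\Sigma$ and $\eta$ small, and use (5.1). ∎

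## 7. The partition function

Put $Z_n(s)=\sum_{Q\in\mathcal Q_n}|Q|^s$. In this section $s$ ranges over a fixed compact interval, on which constants may depend.

For a final level $N$, let $\nu_s$ be the probability on $\mathcal Q_N$ with weights $|I|^s/Z_N(s)$. By Proposition 5.2, the sums $\sum_{I\subset Q}(|I|/|Q|)^s$ are comparable for all $Q\in\mathcal Q_n$. Hence
$$\nu_s(Q)\asymp|Q|^s/Z_n(s)\qquad(Q\in\mathcal Q_n,\ n\le N). \tag{7.1}$$
Also $Z_{n+1}(s)\asymp Z_n(s)$, by (5.1).

**Proposition 7.1.**

(a) For $s\ne t$ there is $\delta>0$ such that, for all large $N$,
$$\log Z_N(s)+\log Z_N(t)-2\log Z_N\big(\tfrac{s+t}2\big)\ge\delta N.$$

(b) There is $\eta\in(0,1)$ such that $(\log Z_N)''(s)\lesssim N^{2-\eta}$ for $N\ge1$.

*Proof.* (a) Let $s>t$, and put $\mathcal A_n=\sum_{Q\in\mathcal Q_n}\sqrt{\nu_s(Q)\nu_t(Q)}$. By Cauchy–Schwarz, $\mathcal A_n$ is nonincreasing and at most $1$. Moreover
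$$\mathcal A_N=\frac{Z_N((s+t)/2)}{\sqrt{Z_N(s)Z_N(t)}}.$$
Apply Corollary 6.3 with $A$ large. By (7.1), if $n+m\le N$, each $Q\in\mathcal Q_n$ contains pieces $I,I'$ of level at most $n+m$ with
$$\frac{\nu_s(I)}{\nu_s(I')}\ge2\,\frac{\nu_t(I)}{\nu_t(I')}.$$
The four conditional probabilities given $Q$ are bounded below in terms of $m$. So the two conditional distributions on level $n+m$ are a definite distance apart. Therefore $\mathcal A_{n+m}\le(1-\delta')\mathcal A_n$ for some $\delta'>0$, and (a) follows.

(b) Let $I$ have law $\nu_s$, and put $S_{k,l}=\log\big(\big|I|_k\big|/\big|I|_l\big|\big)$. By Proposition 5.2, for $Q,Q'\in\mathcal Q_k$ and any real $b$,
$$\mathbb E[(S_{k,l}-b)^2\mid Q]\le C\,\mathbb E[(S_{k,l}-b)^2\mid Q']+C.$$
Take $b=\mathbb E[S_{k,l}\mid Q']$ and average over $Q$. For some $c\in(0,1)$ this gives
$$\operatorname{Var}(S_{k,l}\mid Q')\ge c\operatorname{Var}S_{k,l}-1.$$
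For $j\le k$, the variable $S_{j,k}$ is constant on each $Q'$. So $\operatorname{Var}(S_{j,k}-S_{k,l})\ge c\operatorname{Var}S_{k,l}-1$. The parallelogram law now yields
$$\operatorname{Var}S_{j,l}\le2\operatorname{Var}S_{j,k}+(2-c)\operatorname{Var}S_{k,l}+1.$$
Thus $V(m)=\max_{l-j\le m}\operatorname{Var}S_{j,l}$ satisfies $V(1)\lesssim1$ and $V(2m)\le(4-c)V(m)+1$. Hence $V(N)\lesssim N^{\log_2(4-c)}$. Finally, $(\log Z_N)''(s)=\operatorname{Var}\log|I|$ and $\log|I|=-S_{0,N}+O(1)$. ∎

## 8. Proofs of the theorems

Let $\ell_n^-$ and $\ell_n^+$ be the smallest and largest lengths of pieces of level $n$. Let $\chi_n=-(\log Z_n)'(0)$, which is the average of $-\log|Q|$ over $\mathcal Q_n$. For large $n$ define
$$\gamma_n=\frac{\log q_n}{-\log\ell_n^-},\qquad d_n=\frac{\log q_n}{\chi_n},\qquad Z_n(D_n)=1,\qquad\mathcal T_n=\frac{\log q_n}{-\log\ell_n^+}.$$
By Lemma 3.2 and (5.1), all four sequences stay in a compact subset of $(0,\infty)$. We first identify their upper and lower limits.

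### Local dimensions

By (4.2), $\underline d(E)$ and $\overline d(E)$ are the lower and upper limits of $\log q_n/(-\log r_n(E))$. Thus $\underline d\ge\liminf\gamma_n$ and $\overline d\le\limsup\mathcal T_n$ on $\Sigma$.

By Proposition 5.2, each piece of level $k$ contains, for every $n\ge k$, a piece of level $n$ with length at most $C_k\ell_n^-$. It also contains one with length at least $\ell_n^+/C_k$. Nesting such pieces along rapidly increasing levels gives
$$\gamma=\liminf\gamma_n,\qquad\sup_\Sigma\overline d=\limsup\mathcal T_n. \tag{8.1}$$

By (5.1) and Proposition 7.1(b) at $s=0$,
$$\int(\log r_n+\chi_n)^2\,d\mathcal N\lesssim n^{2-\eta}.$$
In particular $\chi_n=-\int\log r_n\,d\mathcal N+o(n)$. Apply Chebyshev's inequality and Borel–Cantelli along $n=j^b$, with an integer $b>1/\eta$. Since $\log r_n$ and its integral have bounded increments, we get $-\log r_n=\chi_n+o(n)$ almost everywhere, along the full sequence. Hence, $\mathcal N$-almost everywhere,
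$$\underline d=d^-:=\liminf d_n,\qquad\overline d=d^+:=\limsup d_n. \tag{8.2}$$

### Dimensions of the spectrum

The covers $\mathcal Q_n$ give $\dim_H\Sigma\le\liminf D_n$.

If $s>\limsup D_n$, then $\sum_nZ_n(s)<\infty$. The maximal pieces of length at most $\varepsilon$ cover $\Sigma$ and have length comparable to $\varepsilon$. So there are $O(\varepsilon^{-s})$ of them, and $\overline{\dim}_B\Sigma\le\limsup D_n$.

Conversely, place the weights of $\nu_s$ at points of $\Sigma$ and take a weak limit $\nu$ as $N\to\infty$. The sets $Q\cap\Sigma$ are open and closed in $\Sigma$, so $\nu$ satisfies (7.1). Whenever $s\le D_n$ we have $Z_n(s)\ge1$, and therefore
$$\nu\big([E-r_n(E),E+r_n(E)]\big)\lesssim r_n(E)^s\quad\text{for all }E\in\Sigma.$$
So the lower local dimension of $\nu$ is everywhere at least $s$ if $s<\liminf D_n$. The upper one is everywhere at least $s$ if $s<\limsup D_n$. The mass distribution principles give
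$$\dim_H\Sigma=\liminf D_n,\qquad\dim_P\Sigma=\overline{\dim}_B\Sigma=\limsup D_n. \tag{8.3}$$

### Transport

For large $T$, let $n$ be the first level with $\ell_n^+\le1/T$. Then $\ell_n^+\asymp1/T$ and $n\asymp\log T$. We show that, for every phase,
$$c\,T^{-C}q_n^k\le\sum_j|j|^k\mathsf p(j,T)\le C_k(q_n\log T)^k, \tag{8.4}$$
with $C$ independent of $k$.

*Upper bound.* Let $z=E+i/T$ with $E$ bounded, and let $E_0$ be a nearest point of $\Sigma$. There is $l\le n$ with $r_l(E_0)\asymp|z-E_0|$. By (F3), $L(z)\gtrsim1/q_l\ge1/q_n$. By Lemma 2.2 and the equation of $S$, for every $m\ge1$,
$$2+\max\big(|\operatorname{tr}W_{m-1}(z)|,|\operatorname{tr}W_m(z)|\big)\ge\exp(cq_m/q_n).$$

For large $N$, (Q3) gives $m$ with $q_m\asymp N$ such that the words defining $W_{m-1}$ and $W_m$ occur in both $[1,N]$ and $[-N,-1]$. Each of these two matrices is then a quotient of two of the transfer matrices appearing in (Q4). Therefore
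$$\sum_{|j|>N}\mathsf p(j,T)\lesssim T^3e^{-cN/q_n}.$$
Use this for $N\ge C'q_n\log T$, with $C'$ large, and use $\sum_j\mathsf p(j,T)=1$ for the remaining sites. This gives the upper bound.

*Lower bound.* Take $E_0\in\Sigma$ in a longest piece of level $n$, and let $z=E+i/T$ with $|E-E_0|\le1/T$. By (F1) and Lemma 3.2, the points $\Gamma^l(z)$ are bounded for $l\le n+O(1)$.

By Cayley–Hamilton, each positive word in $W_{l-1},W_l$ is a linear combination of
$$\mathcal B_l=(I,\ W_{l-1},\ W_l,\ W_{l-1}W_l),$$
with coefficients polynomial in $\Gamma^l(z)$. So if a matrix is a combination of $\mathcal B_{l+1}$, its left product with $W_l^{b_l}$ is a combination of $\mathcal B_l$, with coefficients at most $C$ times larger.

Iterating, the products in (Q1) of length $O(q_n)$ have norm at most $C^n$. By (Q3), all transfer matrices across at most $q_n+1$ consecutive sites have norm at most $T^C$, for every phase.

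Let $g=(H-z)^{-1}\delta_0$. The equation at site $0$ gives $\max_{|j|\le1}|g(j)|\gtrsim1$. Propagating to the right or to the left, we get $|g(j)|\gtrsim T^{-C}$ for some $j$ with $|j|\in\{q_n,q_n+1\}$. The lower bound now follows from Parseval's formula
$$\mathsf p(j,T)=\frac1{\pi T}\int|\langle\delta_j,(H-E-i/T)^{-1}\delta_0\rangle|^2dE.$$

As $T$ increases, the level $n$ runs through the integers with bounded gaps. So (8.4) gives, for every $\theta$,
$$\mathcal T^-=\liminf\mathcal T_n,\qquad\mathcal T^+=\limsup\mathcal T_n. \tag{8.5}$$

### Proof of Theorem A

The functions $P_n=\log Z_n/\log q_n$ are convex. Their slopes lie in $[-1/\gamma_n,-1/\mathcal T_n]$, and
$$P_n(0)\to1,\qquad P_n'(0)=-1/d_n,\qquad P_n(D_n)=0.$$
Every subsequence has a further subsequence along which $P_n\to P_\infty$ locally uniformly and $(\gamma_n,d_n,D_n,\mathcal T_n)\to(\gamma_\infty,d_\infty,D_\infty,\mathcal T_\infty)$.

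By Proposition 7.1(a), $P_\infty$ is strictly convex. Its slopes lie in $[-1/\gamma_\infty,-1/\mathcal T_\infty]$. The number $-1/d_\infty$ is a subgradient at $0$, and $-1/D_\infty$ is the slope of the chord over $[0,D_\infty]$. Strict convexity therefore gives
$$\gamma_\infty<d_\infty<D_\infty<\mathcal T_\infty.$$
Hence $d_n-\gamma_n$, $D_n-d_n$ and $\mathcal T_n-D_n$ all have positive lower limits. Together with (8.1)–(8.3) and (8.5), this proves everything except $\mathcal T^+<1$.

For $\varphi\in\mathcal F_0$, the Poisson formula reads
$$\frac{u_\varphi(iy)}y=c+\frac1\pi\int\frac{u_\varphi(t)\,dt}{t^2+y^2}.$$
By Lemma 4.2, $u_\varphi$ does not vanish identically on $\mathbb R$, so the right side is strictly decreasing in $y$. By compactness, for $y$ in any fixed compact subset of $(0,\infty)$ there is $b<1$ with $u_\varphi(2iy)\le2^bu_\varphi(iy)$ on $\mathcal F_0$.

For $E\in\Sigma$, every $y\in(0,1]$ is comparable to some $r_n(E)$. So $L(E+2iy)\le2^bL(E+iy)$ for all such $E$ and $y$, and iteration gives $L(E+iy)\gtrsim y^b$. Taking $y=r_n(E)$ and using (F3), we get $r_n(E)^b\lesssim1/q_n$. Hence $\mathcal T^+\le b<1$. ∎

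### Proof of Theorem B

Let $Z_n^{\rm per}$ be the partition function of the purely periodic frequency $[\overline{\mathbf a}]$. If $\alpha_n=[\overline{\mathbf a}]$, then Proposition 5.2 with $n'=0$ gives
$$Z_{n+m}(s)\asymp Z_n(s)\,Z_m^{\rm per}(s).$$
Apply this first to $\alpha=[\overline{\mathbf a}]$. We obtain a convex function $P$ with $\log Z^{\rm per}_{jk}(s)=jP(s)+O(1)$. For every $\alpha$ with eventual period $\mathbf a$ it follows that
$$\log Z_n(s)=\frac nkP(s)+O_\alpha(1),$$
locally uniformly in $s$. The function $P$ is decreasing by Lemma 3.2, and strictly convex by Proposition 7.1(a).

By Proposition 7.1(b), for $0<h<1$ and all $n\ge1$,
$$P(s+h)+P(s-h)-2P(s)\lesssim n^{-1}+n^{1-\eta}h^2.$$
Taking $n\asymp h^{-1-\eta/2}$ makes the right side $o(h)$. So $P$ is differentiable, and being convex it is $C^1$.

We have $\frac kn\log q_n\to P(0)$. Derivatives of convex functions converge where the limit is differentiable, so $\frac kn\chi_n\to-P'(0)$. Also $D_n$ converges to the zero of $P$.

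For $s>0$ we have $(\ell_n^+)^s\le Z_n(s)\le\#\mathcal Q_n\,(\ell_n^+)^s$. Letting $n\to\infty$ and then $s\to\infty$ gives $\frac kn\log\ell_n^+\to P'(+\infty)$. In the same way, $\frac kn\log\ell_n^-\to P'(-\infty)$.

Thus all four sequences converge. Exact-dimensionality and the stated formulas follow from (8.1)–(8.3) and (8.5). The last assertion is the mean value theorem on $[0,D]$. ∎
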